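\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\def\R{\mathbb R}\def\C{\mathbb C}\def\P{\mathbb P}\def\Q{\mathbb Q}
\def\G{\Gamma}\def\D{\Delta}\def\e{\varepsilon}

\begin{document}
\title{Multiplicity and Real Zeros of Finite Map Germs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An isolated zero of multiplicity $\mu$ of a real map $\R^n\to\R^n$ splits under perturbation into $\mu$ complex zeros. Damon and Galligo proved in 1976 that in corank at most two some perturbation makes all of them real. We present two results on higher corank. The first is that their theorem is sharp: there are germs of corank three and arbitrarily large multiplicity for which a fixed proportion of the zeros stays non-real under every perturbation. The second is that, as the corank grows, the largest attainable number of real zeros can be as small as $\mu^{1/2+o(1)}$. We also discuss consequences for stable germs, Hilbert schemes of points and Nash equilibria. Both results follow from an upper bound on the number of real zeros in terms of the irreducible components of curves with prescribed points at infinity.
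\end{abstract}
\maketitle

\section{Introduction}

The basic invariant of an isolated zero of a smooth map $f:(\R^n,0)\to(\R^n,0)$ is its local algebra
$$Q(f)=\R[[x_1,\dots,x_n]]/\langle f_1,\dots,f_n\rangle .$$
The germ is called finite if the multiplicity $\mu(f)=\dim_\R Q(f)$ is finite. The algebra carries precise information about perturbations of $f$. For analytic $f$, the multiplicity is the number of complex zeros into which the origin splits. The number of real zeros, counted with signs, is the signature of a quadratic form on $Q(f)$ (Eisenbud and Levine, 1977; Khimshiashvili, 1977).

The number of real zeros counted without signs depends on the perturbation. Its largest value is the \emph{real multiplicity} $m(f)$, and $m(f)\le\mu(f)$. In one variable the two numbers agree, since $x^\mu$ is a limit of polynomials with $\mu$ real roots. Do they always agree?

This question goes back to Damon and Galligo (1976), who studied real multiplicity as a topological invariant of stable germs $(\R^n,0)\to(\R^l,0)$ with $n\le l$. They proved that it equals the dimension of the local algebra for germs of discrete algebra type and for germs of corank at most two. (The corank is the dimension of the kernel of the differential.) This equality is an ingredient of the topological classification of stable germs (cf.\ Damon, 1976). For $n<l$ it cannot hold in general, for a reason that has nothing to do with the real numbers: some finite algebras are not limits of reduced schemes even over $\C$ (Iarrobino, 1972).

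When $n=l$ that obstruction disappears. The algebra is a complete intersection, so it always deforms to $\mu$ distinct complex points, and the only issue is whether they can be made real. The related problem for plane curves has a positive answer: every reduced real plane curve singularity has a real morsification, even if its branches are not real (Portilla Cuadrado, 2026, following Leviant and Shustin, 2018). For equidimensional map germs we know of no earlier example with $m(f)<\mu(f)$.

The main contribution of this paper is a negative answer in the first corank not covered by Damon and Galligo. We construct germs $(\R^3,0)\to(\R^3,0)$ of arbitrarily large multiplicity with $m(f)\le\frac{929}{930}\,\mu(f)$ (Theorem \ref{three}). Consequently, $m=\mu$ holds for all finite germs of $\R^n$ exactly when $n\le2$ (Corollary \ref{dichotomy}).

In higher corank the two numbers need not even be of the same order. We construct germs of arbitrarily large multiplicity $\mu$ with
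$$2\sqrt{\mu}\ \le\ m(f)\ \le\ 5\sqrt{\mu}\,(\log_2\mu)^2$$
(Theorem \ref{root}). For these germs almost all the zeros of every perturbation are non-real.

The difficulty is that an upper bound on $m(f)$ must cover all perturbations, including those whose zeros cluster at many different scales. Our method looks at one scale only. We take the first $n-1$ equations to define a cone of non-real lines. At a suitable scale, their perturbation converges to an algebraic curve with the same points at infinity as the cone. We show that the way these points are distributed among the irreducible components of the curve bounds the number of real zeros. The passage from deformations of a cone to projective curves with a fixed hyperplane section is that of Pinkham (1974).

Section \ref{S2} fixes the definitions and proves the bound (Proposition \ref{bound}). Section \ref{S3} proves the two theorems. Section \ref{S4} draws consequences for stable germs, Hilbert schemes and finite games, and Section \ref{S5} lists the questions that we leave open.

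\subsection{A motivating example}\label{motiv}
Consider $f=(x^2+y^2,\ x^N)$. The first equation defines two conjugate complex lines, and the second vanishes to order $N$ on each of them, so $\mu(f)=2N$. Neither line has a real point other than the origin, but all the zeros can still be made real. Replace $x^2+y^2$ by $x^2+y^2-\e$, and replace $x^N$ by a monic polynomial in $x$ with $N$ distinct roots in $(-\sqrt\e,\sqrt\e)$. The two lines merge into a circle that carries $2N$ real zeros.

Now let the first equation be $\prod_{j=1}^k(x^2+jy^2)$, and let the second vanish to a different order on each of the $k$ conjugate pairs of lines. We could deform the factors separately, so that each pair gets its own ellipse, or deform the product into one irreducible curve. We will see that the second choice loses real zeros: an irreducible curve can carry only as many as it would if all its lines had the smallest of the orders. In the plane the first choice is always available, because binary forms factor. In three dimensions it need not be.

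\section{Preliminaries}\label{S2}

For multiplicities of holomorphic maps we refer to Arnold, Gusein-Zade and Varchenko (1985, ch.~5). We will use conservation of multiplicity: if $f$ is holomorphic near a closed ball $D\subset\C^n$ and its only zero in $D$ is the center, then every holomorphic map close enough to $f$ has $\mu(f)$ zeros in $D$, counted with multiplicity.

\subsection{Real Multiplicity}

\begin{definition}
The \emph{real multiplicity} $m(f)$ of a finite germ $f$ is the largest $m$ with the following property. There are smooth maps $F_j$, converging to $f$ in the $C^\infty$ topology on a neighborhood of $0$, such that each $F_j$ has $m$ distinct real zeros and these zeros tend to $0$ as $j\to\infty$.
\end{definition}

The zeros are not required to be nondegenerate. Adding new variables $x_i$ together with the equations $x_i=0$ changes neither $\mu$ nor $m$, since the implicit function theorem eliminates these variables from any small perturbation.

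Every finite germ $f$ has a stable unfolding
$$\Phi(x,u)=\Big(f(x)+\sum_i u_i\varphi_i(x),\ u\Big),$$
with the same local algebra and the same corank (Mather, 1969). Damon and Galligo define the real multiplicity of $\Phi$ as the largest $m$ such that every neighborhood of $0$ contains $m$ points with the same image. Such points give zeros of small perturbations of $f$, so this number is at most $m(f)$. Their theorem states that it equals $\dim_\R Q(\Phi)$ when $\Phi$ has corank at most two. Hence $m(f)=\mu(f)$ in corank at most two. We use this only for the positive half of Corollary \ref{dichotomy}.

The next lemma reduces arbitrary perturbations to one-parameter families.

\begin{lemma}\label{arc}
Let $f$ be a polynomial map with $m(f)=m\ge2$. There is a family $F_s$ of real polynomial maps of bounded degree, analytic in $s$, with $F_0=f$, and there are real analytic arcs $z_1(s),\dots,z_m(s)$ with $z_i(0)=0$, which for small $s>0$ are distinct zeros of $F_s$.
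\end{lemma}

\begin{proof}
Let $F_j$ be as in the definition. Let $P_j$ be the Kergin interpolant of $F_j-f$ at the $m$ zeros of $F_j$. This is a polynomial map of degree less than $m$ that agrees with $F_j-f$ at those points. Its coefficients are bounded by a constant times the $C^{m-1}$ norm of $F_j-f$ on a fixed ball, uniformly in the points (Kergin, 1980; Micchelli and Milman, 1980). Thus $P_j\to0$.

It follows that the origin lies in the closure of the semialgebraic set of tuples $(P,z_1,\dots,z_m)$ with $\deg P<m$, the $z_i$ distinct, and $(f+P)(z_i)=0$. The curve selection lemma (Bochnak, Coste and Roy, 1998, Proposition 8.1.13) gives the result.
\end{proof}

\subsection{Cones and Their Extensions}

Let $g=(g_1,\dots,g_{n-1})$ be real forms in $n$ variables, of degrees $2\le d_1\le\dots\le d_{n-1}$. We assume throughout that their common zero set $\G\subset\P^{n-1}(\C)$ consists of $r=d_1\cdots d_{n-1}$ distinct points, \emph{none of them real}. The ideal $\langle g\rangle$ is then radical, and its zero set $C_g\subset\C^n$ is a union of $r$ lines whose only real point is $0$.

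After a real linear change of coordinates, $x_1$ does not vanish on $\G$. We represent each $p\in\G$ by a vector $(1,p')$. The Jacobian matrix of $y\mapsto g(1,y)$ is invertible at $p'$.

\begin{definition}
An \emph{extension} of $g$ is a tuple $G=(G_1,\dots,G_{n-1})$ of complex polynomials with $\deg(G_i-g_i)<d_i$. We write $C_G$ for its zero set in $\C^n$. The extension is \emph{conical} if $C_G$ is a translate of $C_g$.
\end{definition}

The homogenized equations of $G$ define a complete intersection curve $\overline C_G\subset\P^n$, which is therefore connected. It meets the hyperplane at infinity exactly in $\G$, where it is smooth and transverse to that hyperplane. So each point of $\G$ lies on exactly one irreducible component, and a component of degree $d$ contains exactly $d$ points of $\G$. This defines a partition $\pi(G)$ of $\G$, with one block for each component.

Let $h$ be a real polynomial with $h(0)=0$ that does not vanish identically on any line of $C_g$. Let $N_p$ be the order of $h(tp)$ at $t=0$. Since $C_g$ is a reduced curve, the germ $f=(g,h)$ has multiplicity
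$$\mu(f)=\sum_{p\in\G}N_p .$$
The following bound is the main tool of the paper.

\begin{proposition}\label{bound}
Let $f=(g,h)$ be as above, with $m(f)\ge2$. Then $g$ has a real extension $G$ which is not conical and satisfies
\begin{equation}\label{ineq}
m(f)\ \le\ \sum_{B\in\pi(G)}|B|\,\min_{p\in B}N_p .
\end{equation}
\end{proposition}

\begin{proof}
Let $m=m(f)$, and take $F_s=(F_{1,s},\dots,F_{n-1,s},H_s)$ and $z_i(s)$ from Lemma \ref{arc}. After translating by $z_1(s)$ we may assume that $z_1(s)=0$.

\emph{Step 1: normalization.} In the space of real polynomials of degree less than $d_i$, let $J_i$ be the subspace of elements of $\langle g\rangle$, and let $W_i$ be a graded complement. We claim that we may assume that the part of $F_{i,s}$ of degree less than $d_i$ lies in $W_i$.

Choose a basis of $J_i$ consisting of products $x^\beta g_j$; necessarily $d_j<d_i$. Send $x^\beta g_j$ to the $J_i$-component of the part of $x^\beta F_{j,s}$ of degree less than $d_i$. This defines an endomorphism of $J_i$ which is the identity at $s=0$, and hence is invertible for small $s$. So we can remove the $J_i$-component from $F_{i,s}$ by subtracting a combination of the $x^\beta F_{j,s}$ whose coefficients are analytic in $s$ and vanish at $s=0$. We do this for $i=1,\dots,n-1$ in turn. It changes neither $F_0$ nor the ideal generated by $F_s$.

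\emph{Step 2: the extension $G$.} Let $F^{(e)}_{i,s}$ be the homogeneous part of $F_{i,s}$ of degree $e$. Suppose that all the parts with $e<d_i$ vanished identically in $s$. For a real unit vector $\xi$ and $0<t\le1$ we would have $t^{-d_i}F_{i,s}(t\xi)=g_i(\xi)+O(s)$. As $g$ has no zero on the real unit sphere, this would force $z_2(s)=0$, a contradiction. Therefore
$$\alpha=\min_{i,\ e<d_i}\ \frac{\operatorname{ord}_sF^{(e)}_{i,s}}{d_i-e}$$
is a positive rational number. Replacing $s$ by a power of $s$, we make $\alpha$ an integer. Put
$$\rho=s^\alpha,\qquad G_{i,s}(x)=\rho^{-d_i}F_{i,s}(\rho x)\quad(i<n).$$
The tuple $G_s$ is analytic in $s$, and $G=G_0$ is a real extension of $g$. It satisfies $G(0)=0$, $G_i-g_i\in W_i$ and $G\ne g$.

Suppose that $C_G=o+C_g$. The vertex $o$ is the only singular point of $C_G$, so it is real, and then it is the only real point of $C_G$. Thus $o=0$. But then $G_i\in\langle g\rangle$, so $G_i-g_i\in J_i\cap W_i=0$ for all $i$, a contradiction. Hence $G$ is not conical.

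\emph{Step 3: annuli without real points.} Write $x=t(1,y)$ and $\tau=\rho/t$. Then $t^{-d_i}F_{i,s}(x)=\Psi_i(y,t,\tau,s)$, where
$$\Psi_i(y,t,\tau,s)=\sum_{e<d_i}\tau^{d_i-e}\,\frac{F^{(e)}_{i,s}(1,y)}{s^{\alpha(d_i-e)}}+\sum_{e\ge d_i}t^{e-d_i}F^{(e)}_{i,s}(1,y).$$
We regard $\Psi$ as a holomorphic map of the independent variables $y,t,\tau,s$. It satisfies $\Psi(y,t,0,0)=g(1,y)$. For each $p\in\G$, the implicit function theorem gives a holomorphic solution $y=Y_p(t,\tau,s)$ of $\Psi=0$ on a polydisc $|t|,|\tau|,|s|<2\eta$, with $Y_p(t,0,0)=p'$.

Fix a closed ball $D$ centered at $0$ that contains no other complex zero of $f$. We take $\eta$ so small that:
\begin{itemize}
\item the maps $Y_p$ have pairwise disjoint images, which contain no real point;
\item $\partial\Psi/\partial y$ is invertible along these solutions;
\item all the points $t(1,Y_p)$ lie in the interior of $D$.
\end{itemize}
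For small $s>0$ define
$$\phi_{p,s}(t)=H_s\big(t\,(1,Y_p(t,\rho/t,s))\big),\qquad \rho/\eta\le|t|\le\eta .$$
Each zero of $\phi_{p,s}$ gives a non-real zero of $F_s$ in $D$ with the same multiplicity, and different $p$ give different zeros.

On the outer circle $|t|=\eta$, the function $\phi_{p,s}$ converges uniformly to $h(tp)$ as $s\to0$. So for small $s$ it has winding number $N_p$ on that circle, and $\log|\phi_{p,s}|=O(1)$ there.

\emph{Step 4: the inner circle.} Put $t=\rho w$, with $1/\eta<|w|<2/\eta$. The function $\phi_{p,s}(\rho w)$ is holomorphic in $(w,s)$, for $s$ in a small complex disc, and by Step 3 it is not identically zero. Write it as $s^{\theta_p}\psi_p(w,s)$ with $\psi_p(\cdot,0)\not\equiv0$. We claim that $\theta_p$ depends only on the block of $\pi(G)$ that contains $p$.

Let $K$ be the component of $C_G$ whose closure contains $p$. Let $K^\circ$ be the set of points of $K$ at which the Jacobian matrix of $G$ has rank $n-1$. It is the complement of a finite set in an irreducible complex curve, so it is connected. Near each point of $K^\circ\times\{0\}$, the set $X=\{(x,s):G_s(x)=0\}$ is a smooth surface, on which $s$ is a local equation of $K^\circ$. The order of vanishing of the function $H_s(\rho x)$ on $X$ along $K^\circ$ is locally constant, and hence constant. The map
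$$(w,s)\mapsto\big(w\,(1,Y_p(\rho w,1/w,s)),\ s\big)$$
is a chart of $X$ along an open subset of $K^\circ$. So this order equals $\theta_p$, which proves the claim. We write $\theta_B$ for the common value on a block $B$.

\emph{Step 5: counting.} Choose $R\in(1/\eta,2/\eta)$ such that no $\psi_p(\cdot,0)$ vanishes on $|w|=R$. For $p\in B$, we have $\log|\phi_{p,s}|=\theta_B\log s+O(1)$ on the circle $|t|=R\rho$. Let $\nu_p$ be the number of zeros of $\phi_{p,s}$ in $R\rho<|t|<\eta$, with multiplicity.

By Jensen's formula, the mean of $\log|\phi_{p,s}|$ over a circle centered at $0$ is a convex function of the logarithm of the radius. Its slope is $N_p$ at radius $\eta$ and $N_p-\nu_p$ at radius $R\rho$. The slope of the chord between these two radii is
$$\frac{-\theta_B\log s+O(1)}{-\alpha\log s+O(1)}=\frac{\theta_B}{\alpha}+o(1).$$
Therefore
$$N_p-\nu_p\ \le\ \frac{\theta_B}{\alpha}+o(1)\ \le\ N_p\qquad\text{for all }p\in B.$$
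The second inequality gives $\theta_B/\alpha\le\min_{q\in B}N_q$. Since $N_p-\nu_p$ is an integer, the first then gives $N_p-\nu_p\le\min_{q\in B}N_q$ for small $s$.

Finally, $F_s$ has $\sum_pN_p$ zeros in $D$, counted with multiplicity, and at least $\sum_p\nu_p$ of them are non-real. Hence $m\le\sum_p(N_p-\nu_p)$, and \eqref{ineq} follows.
\end{proof}

\begin{example}
We return to subsection \ref{motiv}, with $g=\prod_{j=1}^k(x^2+jy^2)$. The extension $G=\prod_j(x^2+jy^2-1)$ is not conical, and its blocks are the conjugate pairs. Since $N_p=N_{\bar p}$, the right side of \eqref{ineq} is $\mu(f)$, in agreement with the theorem of Damon and Galligo. For an irreducible extension, the right side is only $2k\min_pN_p$.
\end{example}

\section{Multiplicity and Real Zeros}\label{S3}

By Proposition \ref{bound}, a gap between $m$ and $\mu$ appears if every non-conical extension has a block on which $N_p$ is not constant. In three variables we obtain such a block from the geometry of cubic surfaces. We use the classical fact that a complex cubic surface with isolated singularities is either a cone or contains at most $27$ lines (cf.\ Bruce and Wall, 1979).

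\begin{theorem}\label{three}
For every integer $N\ge30$ there is a polynomial germ $f:(\R^3,0)\to(\R^3,0)$ of corank three with
$$\mu(f)=930N\qquad\text{and}\qquad m(f)\le929N .$$
\end{theorem}

\begin{proof}
Let $E=\{g_1=0\}$ be a smooth real plane cubic in Weierstrass form. Write $E(\C)=\C/\Omega$, where complex conjugation acts by $z\mapsto\bar z$ and three points are collinear exactly when their sum is zero. Choose small distinct real numbers $a_1,\dots,a_{30}$ with sum zero, and a small $b>0$. Put
$$p_j=a_j+ib,\qquad \bar p_j=a_j-ib,\qquad q_j=-2a_j .$$
These are $90$ distinct points of $E$, and the $p_j$ are not real. The three points $p_j,\bar p_j,q_j$ are the intersection of $E$ with a real line $\{\ell_j=0\}$.

The $60$ points $p_j,\bar p_j$ have sum zero. By Abel's theorem and the projective normality of plane curves, they are cut out on $E$ by a form $g_2$ of degree $20$. The set is invariant under conjugation, so $g_2$ can be taken real. Thus $g=(g_1,g_2)$ satisfies the assumptions of Section \ref{S2}, with $\G=\{p_j,\bar p_j:1\le j\le30\}$.

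\begin{lemma}\label{cubic}
If $G$ is an extension of $g$ and every block of $\pi(G)$ is contained in one of the pairs $\{p_j,\bar p_j\}$, then $G$ is conical.
\end{lemma}

\begin{proof}[Proof of the Lemma]
Every component of $\overline C_G$ is a line or an irreducible conic. Let $S\subset\P^3$ be the cubic surface defined by $G_1$. Its section at infinity is the smooth curve $E$, so $S$ is irreducible and has isolated singularities.

We claim that for each $j$ the surface $S$ contains a line through $p_j$ or through $q_j$. This is clear if the component through $p_j$ is a line. Otherwise it is a conic through $p_j$ and $\bar p_j$. The plane of this conic meets infinity in $\{\ell_j=0\}$, and it meets $S$ in the conic and a residual line. The residual line passes through the remaining point $q_j$ of $E\cap\{\ell_j=0\}$.

A line on $S$ has exactly one point at infinity, because $E$ contains no line. So we have found $30$ distinct lines on $S$, and $S$ must be a cone. Since $E$ is smooth, the vertex $o$ is not at infinity, and $S$ is the cone over $E$.

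A rational curve has no non-constant map to $E$. Projecting from $o$, we see that every line or irreducible conic on $S$ is a ruling. Hence all the components of $\overline C_G$ are lines through $o$, and $C_G=o+C_g$.
\end{proof}

Choose real coordinates in which $x_1$ does not vanish on $\G$, and set
$$h=\sum_{j=1}^{30}x_1^{\,jN-29}\prod_{i\ne j}\ell_i .$$
On the lines $\C p_j$ and $\C\bar p_j$, the $j$-th term is the only one that does not vanish identically. Hence $N_{p_j}=N_{\bar p_j}=jN$. The germ $f=(g_1,g_2,h)$ has corank three and multiplicity $2N(1+\dots+30)=930N$.

We may assume that $m(f)\ge2$. Let $G$ be the extension given by Proposition \ref{bound}. By Lemma \ref{cubic}, some block of $\pi(G)$ meets two different pairs. One point $p$ of this block has $N_p$ at least $N$ above the minimum over the block. So \eqref{ineq} gives $m(f)\le\mu(f)-N$.
\end{proof}

\begin{corollary}\label{dichotomy}
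The equality $m(f)=\mu(f)$ holds for all finite germs $f:(\R^n,0)\to(\R^n,0)$ if and only if $n\le2$.
\end{corollary}

\begin{proof}
For $n\le2$ this is the theorem of Damon and Galligo. For $n\ge3$, add the equations $x_4=\dots=x_n=0$ to a germ from Theorem \ref{three}.
\end{proof}

Theorem \ref{three} loses only a small proportion of the zeros, because it uses a single block. To lose almost all of them, we need a cone all of whose non-conical extensions are almost irreducible. Very general intersections of quadrics have this property.

\begin{theorem}\label{root}
For every $n\ge30$ there is a polynomial germ $f:(\R^n,0)\to(\R^n,0)$ of corank $n$ whose multiplicity $\mu=\mu(f)$ is at least $2^{2n-3}$, and for which
$$2\sqrt\mu\ \le\ m(f)\ \le\ 5\sqrt\mu\,(\log_2\mu)^2 .$$
\end{theorem}

\begin{proof}
Let $g_1,\dots,g_{n-1}$ be real quadratic forms whose coefficients are algebraically independent over $\Q$, with $g_1$ positive definite. Then $\G$ consists of $r=2^{n-1}$ distinct non-real points, and $x_1$ vanishes at none of them. Put $k=10n^2$. For $n\ge30$ we have $r>k^2$.

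An extension of $g$ has the form $G=g+L+c$, with $L$ linear and $c$ constant. We identify it with its vector of coefficients $a=(L,c)\in\C^\kappa$, where $\kappa=n^2-1$. Besides the partition $\pi(G)$, we attach to $G$ a graph $\gamma(G)$ on $\G$: two points are joined if the tangent lines to $\overline C_G$ at these points meet.

We first show that few partitions and graphs occur. The linear criterion in the proof is the recombination test used in factorization algorithms (cf.\ Lecerf, 2006), and the count is in the style of Heintz (1983).

\begin{lemma}\label{count}
As $G$ ranges over the extensions of $g$, the pair $(\pi(G),\gamma(G))$ takes at most $r^{5n^2}$ values.
\end{lemma}

\begin{proof}[Proof of the Lemma]
Put $T=1/x_1$. The branch of $\overline C_G$ at $p$ is $x=T^{-1}(1,Y_p(T))$, where $Y_p$ is the power series determined by
$$g(1,Y_p)+T\,L(1,Y_p)+T^2c=0,\qquad Y_p(0)=p'.$$
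By induction on $j$, the coefficient of $T^j$ in $Y_p$ is a polynomial of degree at most $j$ in $a$. The coefficient of $T$ is linear in $a$.

The tangent line at $p$ is $v_p+\C p$, where $v_p=(0,Y_p'(0))$. So $p$ and $q$ are joined exactly when $v_p-v_q\in\operatorname{span}(p,q)$. This condition defines a linear subspace of $\C^\kappa$. The graph is determined by the intersection of those subspaces that contain $a$, and at most $\kappa$ of them are needed to cut out this intersection. Hence there are at most $r^{2\kappa}$ graphs.

To count partitions, fix a linear form $\lambda$ that takes distinct values at the vectors $p\in\G$. Put $y_p(T)=\lambda(1,Y_p(T))$ and
$$\Phi_B(T,U)=\prod_{p\in B}\big(U-y_p(T)\big)\quad(B\in\pi(G)),\qquad \Phi=\prod_B\Phi_B .$$
Let $x_0$ be the homogenizing variable. The projection $(x_0:x_1:\lambda)$ is defined on all of $\overline C_G$. It maps the component with block $B$ onto an irreducible plane curve of degree at most $|B|$, which has $|B|$ distinct points on the line $x_0=0$. This image therefore has degree $|B|$, and $\Phi_B$ is its equation in the chart $x_1=1$. So $\Phi_B$ is an irreducible polynomial of total degree $|B|$.

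For $e\in\C^\G$ define
$$R_e(T,U)=\sum_{p\in\G}e_p\prod_{q\ne p}\big(U-y_q(T)\big).$$
We claim that $e$ is constant on the blocks of $\pi(G)$ if and only if
\begin{equation}\label{test}
\text{the coefficient of $T^jU^i$ in $R_e$ vanishes whenever $i+j\ge r$ and $j\le r^2$.}
\end{equation}
If $e$ equals $e_B$ on each block $B$, then $R_e=\sum_Be_B\,(\partial_U\Phi_B)\,\Phi/\Phi_B$. This is a polynomial of degree less than $r$, so \eqref{test} holds.

Conversely, assume \eqref{test}, and let $R$ be the part of $R_e$ of total degree less than $r$. On the branch $U=y_p(T)$ we have $R_e=e_p\,\partial_U\Phi$. Thus the polynomial $R-e_p\,\partial_U\Phi$, of degree less than $r$, vanishes to order greater than $r^2$ on that branch. By B\'ezout's theorem it is divisible by $\Phi_B$, where $B$ is the block of $p$. If $p,q\in B$, then $\Phi_B$ divides $(e_p-e_q)\,\partial_U\Phi$. Since $\partial_U\Phi(0,y_p(0))\neq0$, this forces $e_p=e_q$. The claim is proved.

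Condition \eqref{test} reads $M(a)e=0$, where $M(a)$ is a matrix with $r$ columns whose entries are polynomials of degree at most $r^2$ in $a$. By the claim, $\ker M(a)$ and $\pi(G)$ determine each other, and $M(a)$ has rank less than $r$.

For $0\le j<r$, the set $V_j=\{a:\operatorname{rank}M(a)\le j\}$ is defined by polynomials of degree at most $r^3$. By B\'ezout's inequality it has at most $r^{3\kappa}$ irreducible components (Heintz, 1983). In each component, the points of rank exactly $j$ form a Zariski open, and hence connected, subset. On this subset $\ker M(a)$ varies continuously and takes finitely many values, so it is constant. There are therefore at most $r^{3\kappa+1}$ partitions. The number of pairs is at most $r^{5\kappa+1}\le r^{5n^2}$.
\end{proof}

We combine this count with two known facts.

First, the Galois group of $\G$ over the field generated by the coefficients of $g$ is the full symmetric group. Indeed, this group contains the monodromy group of the family of all complete intersections of $n-1$ quadrics. That group is the full symmetric group by the uniform position lemma (Harris, 1979), applied to the quadric sections of a smooth curve cut out by $n-2$ quadrics.

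Second, suppose that $r>8$ and $1\le k\le r/4$. Then a subgroup of $\operatorname{Sym}(\G)$ of index less than $\binom rk$ contains the alternating group of $\G\setminus\D$, for some $\D\subset\G$ with $|\D|<k$ (Dixon and Mortimer, 1996, Theorem 5.2B).

\begin{lemma}\label{giant}
If $G$ is not conical, then $\pi(G)$ has a block with more than $r-k$ points.
\end{lemma}

\begin{proof}[Proof of the Lemma]
Every permutation of $\G$ is induced by an automorphism of the field $\C$ that fixes the coefficients of $g$. Such an automorphism takes $G$ to another extension of $g$, and it transports the partition and the graph. By Lemma \ref{count}, the stabilizer of $(\pi(G),\gamma(G))$ in $\operatorname{Sym}(\G)$ has index at most
$$r^{5n^2}=r^{k/2}<(r/k)^k\le\binom rk .$$
So the stabilizer contains the alternating group of $\G'=\G\setminus\D$, for some $\D$ with $|\D|<k$. This group fixes $\D$ pointwise and is doubly transitive on $\G'$.

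If some point of $\G'$ shares its block with any other point of $\G$, then all of $\G'$ lies in one block, and we are done. Suppose instead that each $p\in\G'$ is a block by itself. Its component is then a line $K_p$, which is its own tangent line. By double transitivity, either any two of these lines meet, or no two of them do.

Suppose that any two meet. A hyperplane of $\P^{n-1}$ contains at most $2^{n-2}=r/2$ points of $\G$, by B\'ezout's inequality, so $\G'$ spans $\C^n$. In particular the lines $K_p$ are not coplanar, and so they all pass through one point $o\in\C^n$. Write $G(x+o)=g(x)+L'(x)+c'$. This map vanishes on $\C p$ for every $p\in\G'$, so $c'=0$ and $L'=0$. Thus $G$ is conical, contrary to assumption.

Suppose that no two meet. Let $K'$ be the union of the remaining components of $\overline C_G$, which has degree $|\D|$. Since $\overline C_G$ is connected, each $K_p$ meets $K'$. This gives $r-|\D|$ distinct singular points of $C_G$ on $K'$. They are zeros of $\det(\partial G_i/\partial x_j)_{j\ge2}$. This polynomial has degree $n-1$, and its leading form is nonzero at every point of $\G$, so it does not vanish identically on any component. Hence $r-|\D|\le(n-1)|\D|$. This gives $r<nk$, which contradicts $r>k^2$.
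\end{proof}

We now construct $h$. Choose a subset $\Lambda\subset\G$ consisting of $k/2$ conjugate pairs. The Hilbert function of $\G$ in degree $d$ is $\sum_{j\le d}\binom{n-1}{j}$, which equals $r$ for $d=n-1$. So there is a form $u$ of degree $n-1$ that equals $1$ on $\Lambda$ and $0$ on $\G\setminus\Lambda$. Averaging it with its conjugate, we may take it real. For $N\ge n$ put
$$f=(g_1,\dots,g_{n-1},\ u+x_1^N).$$
This germ has corank $n$. We have $N_p=n-1$ on $\Lambda$ and $N_p=N$ elsewhere, so
\begin{equation}\label{mu}
\mu(f)=k(n-1)+(r-k)N .
\end{equation}

For the lower bound on $m(f)$ we repeat the construction of subsection \ref{motiv}. Take $p\in\G\setminus\Lambda$. Let $\Pi$ be the real plane whose complexification is spanned by $p$ and $\bar p$, and let $\omega$ be a positive definite quadratic form on $\Pi$ that vanishes at $p$ and $\bar p$. On $\Pi$ we have $g_i=b_i\omega$ and $u=\omega u'$, for real numbers $b_i$ and a real polynomial $u'$ on $\R^n$. The function $x_1$ maps the ellipse $\{\omega=\e\}\subset\Pi$ onto an interval. Let $P_\e$ be a monic polynomial of degree $N$ with distinct roots in the interior of this interval. The map
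$$\big(g_1-b_1\e,\ \dots,\ g_{n-1}-b_{n-1}\e,\ \ u-\e u'+P_\e(x_1)\big)$$
has $2N$ zeros on the ellipse, and it tends to $f$ as $\e\to0$. Hence $m(f)\ge2N$.

For the upper bound, let $G$ be the extension given by Proposition \ref{bound}. The block given by Lemma \ref{giant} has more than $r-k$ points, so it meets $\Lambda$. It therefore contributes at most $r(n-1)$ to \eqref{ineq}. The other blocks together have fewer than $k$ points. Thus
\begin{equation}\label{m}
2N\ \le\ m(f)\ \le\ r(n-1)+kN .
\end{equation}

Take $N=r$. Then $r^2/2\le\mu\le r^2$ by \eqref{mu}, and $2r\le m(f)\le11n^2r$ by \eqref{m}. In particular $\mu\ge2^{2n-3}$, so $n\le\frac{30}{57}\log_2\mu$. Since $r\le\sqrt{2\mu}$ and $11\sqrt2\,(30/57)^2<5$, the theorem follows.
\end{proof}

\begin{remark}\label{fixed}
If we fix $n\ge30$ and let $N\to\infty$ in \eqref{mu} and \eqref{m}, we obtain germs of $\R^n$ with unbounded multiplicity and
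$$\frac{m(f)}{\mu(f)}\ \le\ \frac{10n^2}{2^{n-1}-10n^2}+o(1).$$
\end{remark}

\section{Extensions}\label{S4}

The two theorems carry over to other settings in which a local algebra describes a degenerate solution. In this section $f$ is any germ from Theorem \ref{three} or Theorem \ref{root}.

First, consider a stable unfolding $\Phi$ of $f$. It is equidimensional, it has the same corank and local algebra as $f$, and its real multiplicity in the sense of Damon and Galligo is at most $m(f)$. So their equality fails for equidimensional stable germs of corank three. Moreover, there are equidimensional stable germs of arbitrarily large multiplicity $\mu$ whose real fibers near the origin have at most $\mu^{1/2+o(1)}$ points.

Second, let $Z=\operatorname{Spec}Q(f)$, viewed as a real point of the Hilbert scheme of $\mu(f)$ points in affine $n$-space. If real subschemes $Z_j$ converge to $Z$, then by flatness the components of $f$ are limits of real polynomials of bounded degree that vanish on $Z_j$. So $Z_j$ has at most $m(f)$ real points for large $j$. In particular, affine three-space contains real local complete intersections that are supported at the origin and are not limits of configurations of real points, although they are limits of reduced schemes.

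A third extension concerns finite games. Datta (2003) showed how to encode a polynomial system in the equations for the completely mixed equilibria of a game. Pahl (2026) used the fact that the encoding preserves local algebras to realize every integer as the index of an isolated equilibrium. The same technique transfers our bounds. Define the multiplicity of a completely mixed equilibrium as the multiplicity of the system of payoff differences at that equilibrium.

\begin{corollary}
There is a finite game with an isolated completely mixed equilibrium $\sigma$ of multiplicity $\mu(f)$, and a neighborhood of $\sigma$ in which every game with sufficiently close payoffs has at most $m(f)$ equilibria.
\end{corollary}

\begin{proof}
Let $d=\deg f$, and replace each variable $x_i$ by $d$ copies. Rewrite each monomial of $f$ as a product of distinct copies, and add the linear equations that make consecutive copies equal. This gives a multiaffine system $E_1(X)=\dots=E_{nd}(X)=0$ in $nd$ variables.

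Take $2nd$ players with two actions each, who play their first actions with probabilities $\frac12+X_j$ and $\frac12+Y_j$. Every second action pays $0$. The first action pays $Y_j$ to the player who controls $X_j$, and it pays $E_j(X)$ to the player who controls $Y_j$. Let $\sigma$ be the profile $X=Y=0$.

Near $\sigma$, the equilibria of this game and of nearby games are the zeros of their systems of payoff differences. Eliminating the $Y_j$ and the extra copies by the implicit function theorem, we obtain $f$ for the game itself, and a small perturbation of $f$ for a nearby game. The statement now follows from the definition of $m(f)$.
\end{proof}

\section{Final Remarks}\label{S5}

The constants in Theorem \ref{three} have not been optimized, and we do not know the smallest multiplicity at which $m(f)<\mu(f)$ can occur. Nor do we know whether $m(f)/\mu(f)$ has a positive lower bound in each fixed dimension $n\ge3$. By Remark \ref{fixed}, such a bound would have to decay at least exponentially in $n$.

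Theorem \ref{root} determines the real multiplicity of our examples up to a logarithmic factor. It does not show that $1/2$ is the smallest possible exponent among all finite germs. A conjugate pair of lines can always be merged into an ellipse, as in the proof of \eqref{m}, and this limits what cones of lines can achieve. Curves with singular branches may behave differently. We have not been able to decide whether the real multiplicity can stay bounded while the multiplicity tends to infinity.

\end{document}
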